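# Smooth bubble towers for Schrödinger maps and Landau–Lifshitz flows in every equivariance class $k\ge2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth infinite-time towers of arbitrarily many bubbles for $k$-equivariant Schrödinger maps $\mathbb R^2\to\mathbb S^2$, for every $k\ge2$. This settles the case $k=2$ left open by Yin; there the scales are iterated exponentials. The construction also gives ancient towers for the Landau–Lifshitz flow with any damping. The main tool is a stability estimate governed by the Hopf differential.

## 1. Results

Consider, for $u(t):\mathbb R^2\to\mathbb S^2$,
$$u_t=\alpha(\Delta u+|\nabla u|^2u)+\beta\,u\times\Delta u,\qquad \omega=\alpha+i\beta,\quad|\omega|=1,\quad\alpha\ge0. \tag{1.1}$$
This is the Schrödinger map equation if $\omega=i$, and the harmonic map heat flow if $\omega=1$.

Let $\Pi(w)=(2w,1-|w|^2)/(1+|w|^2)\in\mathbb S^2\subset\mathbb C\times\mathbb R$. A $k$-equivariant map has *profile* $W$ if it equals $\Pi(e^{ik\theta}W(r))$. Put $\omega_j=1$ if $N-j$ is even and $\omega_j=\omega$ otherwise. Given scales $\lambda_1,\dots,\lambda_N$, let $B_j$ be the harmonic map with profile $(\omega_j\lambda_j^k/r^k)^{(-1)^{N-j}}$, and set
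$$\mathcal T_\lambda=e_3+\sum_{j=1}^N\big(B_j-B_j(\infty)\big),\qquad \|f\|_{\mathcal H}=\|\nabla f\|_{L^2}+\|f/r\|_{L^2},\qquad \kappa=\frac{4k^2}{\pi}\sin\frac\pi k.$$

**Theorem 1.** *Let $k\ge2$, $N\ge1$, and let $\omega$ be as in (1.1). There is a $k$-equivariant solution of (1.1), with $u-e_3\in C^\infty((-\infty,-T];H^\infty)$ for some $T$, such that*
$$\|u(t)-\mathcal T_{\lambda(t)}\|_{\mathcal H}\to0\qquad(t\to-\infty).$$
*Here $\lambda_N=1$, and the scales with $j<N$ satisfy $\lambda_j/\lambda_{j+1}\to0$ and the following laws.*

*(a) If $k=2$, then*
$$\lambda_{N-1}=e^{-16|t|/\pi},\qquad \frac{d}{d|t|}\log\frac1{\lambda_j}=\frac{16/\pi+o(1)}{\lambda_{j+1}^2}.$$
*For $2\le n<N$, the $n$-fold iterated logarithm of $1/\lambda_{N-n}$ is $(32/\pi+o(1))|t|$.*

*(b) If $k\ge3$, then $\lambda_j=q_j|t|^{-b_j}$, where*
$$b_j=\tfrac12\Big(\big(\tfrac k{k-2}\big)^{N-j}-1\Big),\qquad q_N=1,\qquad q_j=(b_jq_{j+1}^k/\kappa)^{1/(k-2)}.$$

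Schrödinger maps are invariant under $u(t)\mapsto-u(-t)$, and $\|\nabla u\|_\infty\gtrsim1/\lambda_1$. So (a) gives smooth forward-global Schrödinger maps whose gradient grows faster than any prescribed finite iterate of the exponential.

**Previous results.** The best previous result is due to Yin [1]. Up to symmetries, it is the case $\omega=i$, $k\ge3$ of Theorem 1, with solutions in $\dot H^1\cap\dot H^3$. Existence for $k=2$ is stated there as an expectation.

For the six-dimensional critical NLS, the analogue of $k=2$, Jendrej, Li and Xu [2] constructed two-bubble solutions. For wave maps, Hwang and Kim [3] constructed infinite-time towers for $k\ge3$. Jendrej–Krieger [4] and Krieger–Palacios [5] constructed finite-time towers for $k=2$.

For the heat flow, forward-in-time towers were classified by Kim and Merle [6] for $k\ge3$, and by Jeong and Kim [7] for $k=2$. The latter also found iterated exponentials. Their relative phase is opposite to that of our ancient towers. Ancient towers for the critical semilinear heat equation were constructed in [8].

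**What is new.** To my knowledge, the following are new.

1. The case $k=2$, for every $N\ge2$. Even two bubbles were not known for Schrödinger maps.
2. For $k\ge3$, towers of class $H^\infty$, by a proof independent of [1].
3. Ancient towers for every $\alpha>0$ and $k\ge2$.

We do not treat $k=1$, where towers are expected not to exist [1], nor uniqueness.

**Method.** We build approximate solutions of arbitrary order, as in [9, 10], and conclude by the compactness method of Merle [11]. For $k=2$ we insert one bubble at a time, an idea used for wave maps in [4, 5]. The leading modulation law is the one derived in [1].

The key observation is that the linearized flow grows at a rate controlled by the Hopf differential, rather than by $|\nabla u|^2$. Along a tower this rate is $O(|\lambda_1'/\lambda_1|)$. Only a fixed power of $\lambda_1$ is therefore lost, and no Morawetz estimate is needed.

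## 2. Conventions

We replace $t$ by $-t$. Thus $t\to+\infty$, and all functions are considered for large $t$. A *map* is a $k$-equivariant $\mathbb S^2$-valued $U$ with $U(\infty)=\pm e_3$ and $U-U(\infty)\in C_t^\infty H^\infty$. Vector fields are equivariant and lie in $C^\infty_tH^\infty$.

Let $P(u)$ be the right side of (1.1). The *residual* $R(U)=U_t+P(U)$ is tangent to $U$, and a *solution* is a map with $R(u)=0$. We have
$$P'(u)v=\alpha\big(\Delta v+|\nabla u|^2v+2(\nabla u\cdot\nabla v)u\big)+\beta(u\times\Delta v+v\times\Delta u).$$
If $U$ has profile $W$, then $R(U)=d\Pi(e^{ik\theta}\mathcal E(W))$, where
$$\mathcal E(W)=W_t+\omega\Big[W_{rr}+\frac{W_r}r-\frac{k^2W}{r^2}-\frac{2\bar W}{1+|W|^2}\Big(W_r^2-\frac{k^2W^2}{r^2}\Big)\Big].\tag{2.1}$$
The symmetry $(\iota u)(x_1,x_2)=(u_1,-u_2,-u_3)(x_1,-x_2)$ preserves solutions and replaces $W$ by $1/W$.

We use the standard local theory ([12, 13, 14]; it is classical for the heat flow). Data in $\pm e_3+H^\infty$ generate a unique solution in that class, in the direction of decreasing $t$. It continues as long as its $H^{10}$ norm stays bounded.

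Write $\|\cdot\|=\|\cdot\|_{L^2(\mathbb R^2)}$. The *order* of $\partial_t^l\partial_x^a$ is $2l+|a|$, and at a fixed time
$$|g|_n=\sum_{2l+|a|\le n}\|\partial_t^l\partial_x^ag\|.$$
The notation $O(\varepsilon^{p-})$ means $O(\varepsilon^{p-\delta})$ for every $\delta>0$. Fix a smooth cutoff $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

## 3. Stability

Let $\mathfrak h(u)$ be the difference of the eigenvalues of the quadratic form $\Sigma(v,v)=\sum_j(v\cdot\partial_ju)^2$ on $T_u\mathbb S^2$. This is the modulus of the Hopf differential:
$$\mathfrak h=\Big||u_r|^2-\frac{|u_\theta|^2}{r^2}-2i\frac{u_r\cdot u_\theta}r\Big|=\frac{4\,|W_r^2-k^2W^2/r^2|}{(1+|W|^2)^2}.\tag{3.1}$$
Put $u_\perp=(u_1,u_2)$. Let $\nu(u)\ge0$ be the least number such that
$$-\Delta+k^2r^{-2}(1-2|u_\perp|^2)\ge-\nu(u)$$
on radial functions in $C_c^\infty(\mathbb R^2\setminus0)$. Define
$$\gamma(u)=\|u_t\|_\infty+\|\mathfrak h(u)\|_\infty+\nu(u).$$
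Equivariance gives $k|g_\perp|/r\le|\nabla g|$. Hence, for $g=u-U$,
$$|\gamma(u)-\gamma(U)|\lesssim\|g_t\|_\infty+\|\nabla g\|_\infty(\|\nabla U\|_\infty+\|\nabla g\|_\infty).\tag{3.2}$$

**Lemma 2.** *Let $h_j=\operatorname{sech}(k\log(r/l_j))$ for $1\le j\le N$, with $l_j>0$. If $|u_\perp|^2\le\sum h_j^2+Ar^2$, and $h_ih_j\le Ar^2$ for $i\ne j$, then $\nu(u)\le2k^2NA$.*

*Proof.* We have $-\Delta h_j+k^2r^{-2}h_j=2k^2r^{-2}h_j^3$. So $h=\sum h_j>0$ satisfies
$$\big(-\Delta+k^2r^{-2}(1-2|u_\perp|^2)\big)h\ge-2k^2NAh.$$
Multiply by $f^2/h$, for a test function $f$, and integrate by parts. ∎

**Lemma 3.** *For every $\mathbb R^3$-valued field $v$,*
$$\langle P'(u)v,v\rangle\le2\gamma(u)\|v\|^2+C(1+\|\nabla u\|_{W^{1,\infty}})^2\|u\cdot v\|_{H^1}\|v\|.$$

*Proof.* First let $v$ be tangent, so that $u\cdot\partial_jv=-v\cdot\partial_ju$. The triple product of three tangent vectors vanishes. Integration by parts therefore gives
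$$|\langle u\times\Delta v,v\rangle|=\Big|\int\Sigma(v,u\times v)\Big|\le\frac12\int\mathfrak h|v|^2.$$
The tangential part of $v_\theta=ke_3\times v$ is $ku_3\,u\times v$. Thus
$$|\nabla v|^2\ge(\partial_r|v|)^2+k^2r^{-2}u_3^2|v|^2+\Sigma(v,v).$$
Also $\Sigma(v,v)\ge\frac12(|\nabla u|^2-\mathfrak h)|v|^2$ and $|\nabla u|^2\le2k^2r^{-2}|u_\perp|^2+\mathfrak h$. Since $v(0)=0$, the definition of $\nu$ applies to $|v|$ by density. It gives
$$\langle\Delta v+|\nabla u|^2v,v\rangle\le(\nu+\|\mathfrak h\|_\infty)\|v\|^2.$$
This proves the tangent case.

In general write $v=v^T+nu$, and put $y=2\nabla n\cdot\nabla u+n\Delta u$. The additional terms are
$$\alpha\Big(2\langle y,v^T\rangle-\|\nabla(nu)\|^2+\int|\nabla u|^2n^2-2\langle\operatorname{div}(n\nabla u),v\rangle\Big)+\beta\langle u\times y,v^T\rangle.$$
They have the stated upper bound. ∎

**Lemma 4.** *Let $U$ be a map, $f=R(U)$, and $u=U+g$ a solution. Let $m\ge5$ and $|g|_{2m-2}\le M$. There are constants $K_0,C$, depending on $m,M$, such that if $K\ge K_0+|U-U(\infty)|_{2m+4}$, then*
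$$-\tfrac d{dt}\|g\|\le(2\gamma(u)+K^C|g|_4)\|g\|+\|f\|,\tag{3.3}$$
$$-\tfrac d{dt}\|\partial_t^mg\|\le(C\gamma(u)+K^{-1})\|\partial_t^mg\|+K^C(\|g\|+|f|_{2m}),\tag{3.4}$$
$$|g|_{2m}\le C\|\partial_t^mg\|+K^C(\|g\|+|f|_{2m}).\tag{3.5}$$
*These estimates also hold if $u=U$ is a solution and $g$ is a tangent field with $g_t+P'(u)g=-f$. In that case neither the bound $M$ nor the term $K^C|g|_4$ is needed.*

*Proof.* We have
$$g_t+P'(u)g=-f+\alpha\big(|\nabla g|^2U+2(\nabla u\cdot\nabla g)g\big)+\beta g\times\Delta g,$$
and $u\cdot g=-U\cdot g=|g|^2/2$. Pairing with $g$ and using Lemma 3 gives (3.3).

For the remaining bounds we use one product estimate. Consider a product of derivatives of $U$ and $g$, of total order at most $2m+2$, whose highest derivative of $g$ has order $n$. Put that factor in $L^2$. The other derivatives of $g$ have order at most $m+1$, so they are bounded pointwise by $C|g|_{m+3}\le CM$. The product is therefore $O(K^C|g|_n)$ in $L^2$.

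Write $g_l=\partial_t^lg$. Differentiating $g_t+P(u)-P(U)=-f$ gives
$$\partial_tg_m+P'(u)g_m=-\partial_t^mf-m\beta\,u_t\times\Delta g_{m-1}+O_{L^2}(K^C|g|_{2m-1}).$$
Differentiating $2U\cdot g+|g|^2=0$ gives $\|u\cdot g_m\|_{H^1}\le K^C|g|_{2m-1}$. By Lemma 3,
$$-\tfrac d{dt}\|g_m\|\le C\gamma(u)|g|_{2m}+K^C|g|_{2m-1}+|f|_{2m}.\tag{3.6}$$

On tangent vectors, $\alpha+\beta u\times$ has inverse $\alpha-\beta u\times$. Hence
$$\Delta g=-(\alpha-\beta u\times)g_t+\beta g\times U_t-(|\nabla u|^2u-|\nabla U|^2U)-(\alpha-\beta U\times)f.$$
Apply derivatives of order $2m-2$ to this identity. It then trades two space derivatives for one time derivative, with a top-order constant independent of $K$. Doing this $m$ times gives
$$|g|_{2m}\le C\|g_m\|+K^C(|g|_{2m-1}+|f|_{2m}).\tag{3.7}$$

Conversely, eliminating time derivatives with the equation for $g$ gives $|g|_{2m-1}\le K^C(\|g\|_{H^{2m-1}}+|f|_{2m})$. Interpolating between $L^2$ and $H^{2m}$, we get
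$$K^C|g|_{2m-1}\le K^{-2}|g|_{2m}+K^{C'}(\|g\|+|f|_{2m}).$$
Insert this in (3.7) and (3.6), and use $\gamma(u)\le CK^2$. This gives (3.5) and (3.4).

In the linear case, use the linearizations of the same identities. ∎

Let $\varepsilon(t)$ decrease smoothly to $0$, and set $\Gamma=-\varepsilon'/\varepsilon$.

**Proposition 5.** *Assume $\Gamma\gtrsim\varepsilon$. Let $U_n$ be maps, each defined for large $t$, such that $\gamma(U_n)\lesssim_n\Gamma$ and each $|U_n-U_n(\infty)|_m$ is bounded by a power of $1/\varepsilon$. Suppose that*
$$|U_{n+1}-U_n|_m+|R(U_n)|_m=O(\varepsilon^{p(n,m)}),\qquad\lim_{n\to\infty}p(n,m)=\infty\ \text{ for each }m.$$
*Then there is a solution $u$, defined for large $t$, with $\gamma(u)\lesssim\Gamma$ and the following property. For all $m,J$, we have $|u-U_n|_m=O(\varepsilon^J)$ when $n$ is large enough.*

*Proof.* We may assume that $p(n,m)$ is nondecreasing in $n$. Fix a large $n_0$ and put
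$$\tilde U=U_{n_0}+\sum_{n\ge n_0}(1-\chi(t-t_n))(U_{n+1}-U_n),\qquad U=\tilde U/|\tilde U|.$$
Choose $t_n\to\infty$ so fast that the $n$th term has norm $|\cdot|_m$ at most $2^{-n}\varepsilon^{p(n,m)-1}$ for $m\le n$. Then $|U-U_n|_m=O(\varepsilon^J)$ for large $n$. Consequently $|R(U)|_m=O(\varepsilon^J)$ for all $m,J$, and $\gamma(U)\lesssim\Gamma$ by (3.2).

Solve the equation for $t\le t_*$ with $u(t_*)=U(t_*)$, and let $g=u-U$. All constants below are independent of $t_*$. By the equation, $|g(t_*)|_m=O(\varepsilon(t_*)^J)$ for all $m,J$.

Use Lemma 4 with $m=5$ and with $K$ a large multiple of a power of $1/\varepsilon$. Make the bootstrap assumption $|g|_{10}\le\varepsilon^A$. If $A$ is large, then by (3.2) the growth coefficients in (3.3) and (3.4) are at most $C\Gamma$. Since $-\varepsilon'\gtrsim\varepsilon^2$,
$$\int_t^\infty\Big(\frac{\varepsilon(t)}{\varepsilon(\tau)}\Big)^C\varepsilon(\tau)^J\,d\tau\lesssim\varepsilon(t)^{J-1}\qquad(J>C+1).$$
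Apply Gronwall's inequality to (3.3), then to (3.4), and use (3.5). We get $|g|_{10}\le C_J\varepsilon^J$ for every $J$. This closes the bootstrap on $[T,t_*]$, with $T$ independent of $t_*$.

Induction on $m$ in Lemma 4 now gives $|g|_{2m}\le C_{m,J}\varepsilon^J$ on the same interval. Let $t_*\to\infty$ and apply the Arzelà–Ascoli theorem. The bound on $\gamma(u)$ follows from (3.2). ∎

**Proposition 6.** *Assume $\Gamma\gtrsim1$. Let $u_0$ be a solution with $\gamma(u_0)=o(\Gamma)$ and $|u_0-u_0(\infty)|_m=O(\varepsilon^{0-})$ for all $m$. Let $p>0$, and let $f$ be a tangent field with $|f|_m=O(\varepsilon^{p-})$ for all $m$. Then $v_t+P'(u_0)v=-f$ has a tangent solution with $|v|_m=O(\varepsilon^{p-})$ for all $m$.*

*Proof.* Linearizing $U\cdot R(U)=0$ shows that $\partial_t+P'(u_0)$ preserves tangency. In an orthonormal frame parallel along rays, the equation reads
$$z_t+\omega(\nabla+iA)^2z+a_1z+a_2\bar z=-f,$$
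with $A$ real. The coefficients and their derivatives are bounded on compact time intervals. Since $\operatorname{Re}\omega\ge0$, the usual energy method solves this equation in $H^\infty$ for $t\le t_*$, with $z(t_*)=0$.

Apply the linear case of Lemma 4 with $K=C_{m,\delta}\varepsilon^{-\delta}$. The growth coefficients are $o(\Gamma)$, so the Gronwall factor is $O((\varepsilon(t)/\varepsilon(\tau))^{p/2})$. Hence $|v|_{2m}=O(\varepsilon^{p-C_m\delta})$ for all small $\delta$, uniformly in $t_*$. Let $t_*\to\infty$. ∎

## 4. The case $k=2$

### 4.1. Inserting a bubble

Call a solution $u_0$ *admissible* if its profile is $W_0=a(t)r^2+O(r^4)$ at the origin, and:

- $|a|\gtrsim1$, $a'=o(|a|^2)$, and $a/|a|$ converges;
- $\|\nabla u_0\|_\infty^2\lesssim|a|$, and $|u_0-u_0(\infty)|_m\lesssim|a|^{C_m}$ for all $m$;
- $\gamma(u_0)=o(|a|)$.

For such $u_0$ there is a nonvanishing solution of
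$$\zeta'=-\frac{32}\pi\,\omega a|\zeta|,\qquad\frac\zeta{|\zeta|}-\frac{\omega a}{|a|}\to0.\tag{4.1}$$
Indeed, write $\omega a=|a|e^{ib}$ with $b\to b_\infty$, and $\zeta=\varepsilon e^{i\vartheta}$. The equation becomes
$$\vartheta'=\tfrac{32}\pi|a|\sin(\vartheta-b),\qquad \varepsilon'/\varepsilon=-\tfrac{32}\pi|a|\cos(\vartheta-b).$$
Solutions with $\vartheta(t_*)=b_\infty$ satisfy $|\vartheta(t)-b_\infty|\le\sup_{\tau\ge t}|b(\tau)-b_\infty|$ for large $t\le t_*$. Take a limit as $t_*\to\infty$, and then integrate for $\varepsilon$.

In this section $\varepsilon=|\zeta|$, so $\Gamma=(32/\pi+o(1))|a|$. Since $a'/a=o(\Gamma)$, we have $|a|=O(\varepsilon^{0-})$. Thus all derivatives of $u_0$ and $a$ are $O(\varepsilon^{0-})$, and all derivatives of $\zeta$ are $O(\varepsilon^{1-})$. In particular, Proposition 6 applies to $u_0$.

Let $Q_\zeta$ be the harmonic map with profile $\zeta/r^2$.

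**Theorem 7.** *Let $u_0$ be admissible, and let $\zeta$ satisfy (4.1). There is a solution $u$ with $u(\infty)=u_0(\infty)$ and*
$$\|u-u_0-(Q_\zeta-e_3)\|_{\mathcal H}\to0.$$
*Moreover, $\iota u$ is admissible, with coefficient $(1+o(1))/\zeta$ in place of $a$.*

*Proof of Theorem 1(a).* The stationary solution with profile $r^2$ is admissible, since $\gamma=0$ by (3.1) and Lemma 2. Put $\zeta_N=1$, and apply Theorem 7 a total of $N-1$ times, applying $\iota$ after each insertion. At the first step take $\zeta_{N-1}=\omega e^{-32t/\pi}$.

By (4.1), the phase of $\zeta_j\zeta_{j+1}$ tends to $\omega$, so $\zeta_j/|\zeta_j|\to\omega_j$. After a final application of $\iota$ if necessary, we obtain the stated decomposition and differential law, with $\lambda_j=|\zeta_j|^{1/2}$.

At each step $\lambda_{j+1}^{-1}=O(\lambda_j^{0-})$. For $j\le N-2$, the differential law therefore shows that $\int^t\lambda_{j+1}^{-2}$ lies between $\lambda_{j+1}^{-2+\delta}$ and $t\lambda_{j+1}^{-2}$, up to constants. Hence $\log\log(1/\lambda_j)\sim2\log(1/\lambda_{j+1})$, which gives the last assertion. ∎

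The rest of this section proves Theorem 7.

### 4.2. The equation near the origin

Put $s=r^2$ and $V=sW$. By (2.1), $s\mathcal E(W)$ equals
$$\mathcal N(V)=V_t+\omega\big[4sV_{ss}-4V_s+G_1(s,V)V_s+G_2(s,V)V_s^2\big],$$
where
$$G_1=\frac{16|V|^2}{s^2+|V|^2},\qquad G_2=-\frac{8s\bar V}{s^2+|V|^2}.$$
The corresponding map is
$$U=\frac{\big(2V(x_1+ix_2)^2,\ s^2-|V|^2\big)}{s^2+|V|^2}.\tag{4.2}$$

Choose $s_0=c_0/|a|$, with $c_0$ so small that $|W_0|\le1/10$ on $\Omega=\{0\le s\le3s_0\}$. By smoothness and equivariance, $V_0=sW_0=s^2A(t,s)$ on $\Omega$. Here $A(t,0)=a$, and all derivatives of $A$ are $O(\varepsilon^{0-})$. Put $\chi_0=\chi(s/s_0)$.

Let $\rho=\varepsilon+s$. Define $S^{p,q}$ to consist of the smooth functions on $\Omega$ with
$$|\partial_t^m\partial_s^lf|\le C_{m,l,\delta}\,\varepsilon^{p-\delta}\rho^{q-l}\qquad\text{for all }m,l\text{ and }\delta>0.$$
Indices add under multiplication, and $S^{p+1,q-1}\cup S^{p,q+1}\subset S^{p,q}$. On $s\le2\varepsilon$ only $p+q$ matters. On $s\ge s_0/2$ only $p$ matters.

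Let $E^p$ consist of the functions on $\{s\ge s_0/2\}\subset\mathbb R^2$ all of whose space-time derivatives are $O(\varepsilon^{p-})$ in $L^2$. In formulas, the name of a class stands for one of its elements.

Set
$$G=G_1(s,\zeta)=\frac{16\varepsilon^2}{s^2+\varepsilon^2},\qquad\mu=\frac{s^3}{(s^2+\varepsilon^2)^2},\qquad\mathcal Ab=4sb_s-4b+Gb=\frac{4s}\mu(\mu b)_s,$$
and $L\psi=\mathcal A\psi_s$. Define also
$$B=\frac{8\varepsilon}{\pi\mu}\int_0^s\mu\,\frac{ds'}{s'},\qquad\Lambda(f)=\frac{4\varepsilon}\pi\int_0^{s_0}f\mu\,\frac{ds}s.$$
We have $\int_0^\infty\mu\,ds/s=\pi/(4\varepsilon)$. It follows that $B=\varepsilon\tilde B(s/\varepsilon)$, where $\tilde B$ is smooth on $[0,\infty)$ and $\tilde B(y)-2y$ is a smooth function of $1/y$ at infinity. Thus
$$\mathcal AB=32\varepsilon/\pi,\qquad B-2s\in S^{1,0},\qquad\partial_\varepsilon B\in S^{0,0}.\tag{4.3}$$

Direct integration gives
$$\Lambda(S^{p,0})\subset S^{p,0},\qquad\Lambda(S^{p,1})\subset S^{p+1,0},\qquad\Lambda(1)=1+S^{1,0}.$$
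Differentiate the first identity of (4.3) in $\varepsilon$ and apply $\Lambda$. Since $\Lambda(\mathcal Ab)=\frac{16\varepsilon}\pi(\mu b)(s_0)$, we get
$$\Lambda(B\,\partial_\varepsilon G)=32/\pi+S^{1,0}.\tag{4.4}$$

**Lemma 8.** *Let $f\in S^{p,q}$. Suppose that either $q\ge1$, or $q=0$ and $\Lambda(f)\in S^{p+1,0}$. Then $L\psi=f$ has a solution $\psi\in S^{p,q+1}$.*

*Proof.* Take $\psi(t,0)=0$ and $\psi_s=(4\mu)^{-1}\int_0^sf\mu\,ds'/s'$. For $s\le2\varepsilon$, the substitution $s'=\sigma s$ gives smoothness and the required bounds.

For $s\ge\varepsilon$ we have $\mu\simeq1/s$. If $q\ge1$, the integral is $O(\varepsilon^{p-}s^{q-1})$, a logarithm being absorbed when $q=1$. If $q=0$, it equals
$$\frac\pi{4\varepsilon}\Lambda(f)-\int_s^{s_0}f\mu\,\frac{ds'}{s'}=O(\varepsilon^{p-}/s).$$
Differentiating these formulas gives the derivative bounds. ∎

**Lemma 9.** *Let $V=V_0+\zeta+\varphi$ with $\varphi\in S^{1,1}$.*

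*(a) $\mathcal N(V_0+\zeta)=\zeta'+2\omega asG+S^{1,1}$.*

*(b) If $\psi\in S^{p,q}\cap S^{1,1}$, then $\mathcal N(V+\psi)-\mathcal N(V)=\omega L\psi+S^{p,q}$.*

*(c) If $V_s-aB\in S^{0,2}$ and $c=c(t)\in S^{p,0}$ with $p\ge2$, then*
$$\mathcal N(V+c)-\mathcal N(V)=c'+\omega aB\,\partial_\varepsilon G\,\operatorname{Re}(\bar\zeta c)/\varepsilon+S^{p,1}.$$

*(d) If $\psi\in S^{p,2}$ with $p\ge1$, then $\mathcal N(V+\psi)-\mathcal N(V)=\mathcal N'(V_0)\psi+S^{p+1,0}$.*

*Proof.* We have
$$V-\zeta\in S^{0,2},\qquad V_s\in S^{0,1},\qquad s^2+|V|^2\simeq\rho^2.$$
For the last relation, note that $|V|\lesssim\rho$, and that $V=\zeta(1+o(1))$ when $s\le\varepsilon$. It also holds along the segment from $\zeta$ to $V$.

Let $d$ denote the real differential in $V$. The $G_i$ are homogeneous of degree zero, so $d^jG_i(s,V)\in S^{0,-j}$. Consequently
$$G_1(s,V)-G\in S^{0,1},\qquad dG_1(s,V)-dG_1(s,\zeta)\in S^{0,0}.$$
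Now integrate
$$\mathcal N'(V)\psi=\psi_t+\omega\big[4s\psi_{ss}-4\psi_s+(G_1+2G_2V_s)\psi_s+(V_s\,dG_1+V_s^2\,dG_2)\psi\big]$$
along the segment from $V$ to $V+\psi$. This gives (b). It also gives (c), because $dG_1(s,\zeta)c=\partial_\varepsilon G\operatorname{Re}(\bar\zeta c)/\varepsilon$.

For (d), compare the two coefficients in parentheses at $V$ and at $V_0$. On $s\ge\varepsilon$, both $V-V_0$ and its $s$-derivative lie in $S^{1,0}$. The coefficients therefore differ by $S^{1,-1}$, which suffices. On $s\le2\varepsilon$, they lie in $S^{0,0}$ at both $V$ and $V_0$; for $V_0$, use $G_i(s,V_0)=G_i(1,sA)$. The error there is in $S^{p,1}=S^{p+1,0}$.

For (a), subtract $\mathcal N(V_0)=0$ to get
$$\mathcal N(V_0+\zeta)=\zeta'+\omega\sum_{i=1}^2\big[G_i(s,V_0+\zeta)-G_i(s,V_0)\big](\partial_sV_0)^i.$$
We claim that the first bracket is $G+S^{1,0}$. On $s\le2\varepsilon$ this follows from the estimates above and $G_1(s,V_0)\in S^{0,2}$. On $s\ge\varepsilon$, since $G_1(s,0)=0$, the difference from $G$ is
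$$\int_0^1\!\!\int_0^1d^2G_1(s,\sigma\zeta+\tau V_0)[\zeta,V_0]\,d\sigma\,d\tau\in S^{1,0}.$$
The second bracket lies in $S^{1,-1}$. Finally $\partial_sV_0=2as+S^{0,2}$ and $G\in S^{2,-2}$, which gives (a). ∎

### 4.3. Approximate solutions of arbitrary order

Call a map $U$ *good* if $U-u_0\in E^1$ and, on $\Omega$, it has profile $V/s$ with
$$V-V_0-\zeta\in S^{1,1},\qquad V_s-aB\in S^{0,2}.$$
Say that it has *type* $(p,q)$ if in addition $\mathcal N(V)\in S^{p,q}$ and $R(U)\in E^p$.

To start, let $\varphi_1=a\int_0^s(B-2s')\,ds'\in S^{1,1}$. By (4.1) and (4.3),
$$\omega L\varphi_1=-\zeta'-2\omega asG.$$
Take $V=V_0+\chi_0(\zeta+\varphi_1)$ on $\Omega$, and $U=u_0$ elsewhere. By Lemma 9(a),(b), this is a good map of type $(1,1)$.

The following three steps pass from type $(p,1)$ to type $(p+1,1)$. On $\Omega$, each correction of $V$ is in $S^{1,2}$, up to a function of $t$ in $S^{2,0}$. Goodness is therefore preserved.

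**Step 1: from $(p,1)$ to $(p,\infty)$.** Suppose the type is $(p,q)$ with $q\ge1$. Solve $\omega L\psi=-\mathcal N(V)$ by Lemma 8, and add $\psi_{q+1}=\chi_0\psi\in S^{p,q+1}$ to $V$. The cutoff errors are supported in $s\ge s_0$, where the second index is irrelevant. By Lemma 9(b), the new type is $(p,q+1)$.

Repeat this for all $q$, and form the asymptotic sum
$$\psi=\sum_{q\ge2}\chi(\rho/\delta_q)\psi_q.$$
Each $S^{p,q-1}$ seminorm of the $q$th term is $O(\delta_q)$, while $(1-\chi(\rho/\delta_q))\psi_q\in S^{p,\infty}$. Also, the $q$th term vanishes until $\varepsilon\le2\delta_q$, so there is a common time interval of definition. If $\delta_q\to0$ fast enough, then $\psi-\sum_{q<n}\psi_q\in S^{p,n}$ for every $n\ge2$. By Lemma 9(b), adding $\psi$ to the original $V$ gives type $(p,\infty)$.

**Step 2: from $(p,\infty)$ to $(p+1,0)$.** Put $\tilde f=(1-\chi(s/\varepsilon))\mathcal N(V)$. Then $\mathcal N(V)-\tilde f$ lies in every class $S^{p',q'}$. Moreover, $e^{2i\theta}\tilde f/s$ is smooth in $x$, with all derivatives $O(\varepsilon^{p-})$.

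Let $w_0=e^{2i\theta}W_0$, and let $\pi_0$ be the projection onto $T_{u_0}\mathbb S^2$. Apply Proposition 6 to
$$f=\chi_0\,d\Pi_{w_0}(e^{2i\theta}\tilde f/s)+(1-\chi_0)\pi_0R(U).$$
On $\Omega$, write the resulting field as $v=d\Pi_{w_0}(e^{2i\theta}\psi/s)$. By equivariance, $\psi/s^2$ is smooth, with derivatives $O(\varepsilon^{p-})$. Hence $\psi\in S^{p,2}$.

Since $u_0$ is an exact solution, linearization at $u_0$ commutes with the change of coordinates. Thus $\mathcal N'(V_0)\psi=-\tilde f$ on $s\le s_0$. Lemma 9(d) gives $\mathcal N(V+\psi)\in S^{p+1,0}$ there.

Let $U^{\rm in}$ have profile $(V+\psi)/s$. Let $U^{\rm new}$ be the normalization to unit length of
$$\chi_0U^{\rm in}+(1-\chi_0)(U+v).$$
Because $U-u_0\in E^1$ and $2p\ge p+1$, we have $U^{\rm new}=U+v+E^{p+1}$ and $f=R(U)+E^{p+1}$. Therefore
$$R(U^{\rm new})=R(U)+v_t+P'(u_0)v+E^{p+1}\in E^{p+1}.$$

**Step 3: from $(p,0)$ to $(p,1)$, for $p\ge2$.** Solve
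$$c'+\frac{32}\pi\omega a\frac{\operatorname{Re}(\bar\zeta c)}\varepsilon=-\Lambda(\mathcal N(V)).$$
The coefficient of $c$ has norm $(1+o(1))\Gamma$. So the propagator from $\tau\ge t$ to $t$ is $O((\varepsilon(t)/\varepsilon(\tau))^{3/2})$. Since $p\ge2$, integration from infinity gives $c=O(\varepsilon^{p-})$. The equation then gives $c\in S^{p,0}$.

Add $\chi_0c$ to $V$. By Lemma 9(c) and (4.4), the new residual $f\in S^{p,0}$ satisfies $\Lambda(f)\in S^{p+1,0}$. Solve $\omega L\psi=-f$ by Lemma 8, and add $\chi_0\psi\in S^{p,1}$. Lemma 9(b) gives type $(p,1)$.

We have obtained good maps $U_n$ of type $(n,1)$ for all $n$. Consecutive maps differ by $S^{n,1}$ in $V$, and by $E^n$ on $s\ge s_0/2$. In (4.2), each derivative costs at most a fixed power of $1/\varepsilon$. So the hypotheses of Proposition 5 hold, once we check $\gamma(U_n)\lesssim_n|a|$.

### 4.4. Conclusion of the proof of Theorem 7

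Let $U$ be good. On $s\ge\varepsilon^{1/4}$, the function $(U-u_0)/r$ and the first space-time derivatives of $U-u_0$ are $O(\varepsilon^{1/2})$ in $L^2\cap L^\infty$. In this region, admissibility therefore gives
$$|U_t|+|\nabla U|^2+\mathfrak h(U)+|U_\perp|^2/r^2\lesssim|a|.$$

On $s\le\varepsilon^{1/4}$, elements of $S^{0,2}$ are $o(\rho)$. Hence $|V_s|+|V_t|\lesssim|a|\rho$. By (3.1) and (4.2),
$$|U_t|=\frac{2s|V_t|}{s^2+|V|^2}\lesssim|a|,\qquad\mathfrak h(U)=\frac{16s^2|V_s||2V-sV_s|}{(s^2+|V|^2)^2}\lesssim|a|.$$
Put $\tilde\zeta=V(t,0)=\zeta+S^{2,0}$. Then $|V-\tilde\zeta|\lesssim|a|\rho s$, so in the same region
$$|U-Q_{\tilde\zeta}|\lesssim|a|r^2,\qquad|\nabla(U-Q_{\tilde\zeta})|\lesssim|a|r.$$

Lemma 2, with the single scale $|\tilde\zeta|^{1/2}$, now gives $\nu(U)\lesssim|a|$. Thus $\gamma(U)\lesssim|a|$.

The same estimates give $\|\nabla U\|_\infty^2\lesssim1/\varepsilon$ and
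$$\|U-u_0-(Q_\zeta-e_3)\|_{\mathcal H}\to0.$$
Here we use that $\tilde\zeta/\zeta\to1$, that $u_0-e_3\to0$ in $\mathcal H(s\le\varepsilon^{1/4})$, and that $Q_\zeta-e_3\to0$ in $\mathcal H(s\ge\varepsilon^{1/4})$.

Let $u$ be given by Proposition 5. Compare it with $U_n$ for large $n$. Their difference vanishes at the origin, so $\|u-U_n\|_{\mathcal H}\lesssim|u-U_n|_3$. Thus $u$ has all the properties just proved, and its norms $|u-u(\infty)|_m$ are bounded by powers of $1/\varepsilon$.

The profile of $\iota U_n$ is $s/V$. Hence the coefficient $\tilde a$ of $\iota u$ satisfies
$$\tilde a=1/\zeta+O(\varepsilon^{0-}),\qquad\tilde a'=O(\varepsilon^{-3/2})=o(|\tilde a|^2).$$
Finally $\gamma(\iota u)\lesssim|a|=o(|\tilde a|)$. So $\iota u$ is admissible. ∎

## 5. The case $k\ge3$

Assume $N\ge2$, since $N=1$ is trivial. We treat all bubbles at once, and use Proposition 5 with $\varepsilon=\Gamma=1/t$. The scales of Theorem 1(b) satisfy
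$$\kappa(\lambda_j/\lambda_{j+1})^k=b_j\lambda_j^2/t\qquad(j<N).\tag{5.1}$$

### 5.1. The profile

Write $W=e^F$ and $D=r\partial_r$. Then $|U_\perp|=\operatorname{sech}\operatorname{Re}F$, and $\mathcal E(W)/W$ equals
$$\mathcal M(F)=F_t+\omega r^{-2}\big[D^2F-\tanh(\operatorname{Re}F)\big((DF)^2-k^2\big)\big].$$
Note that $\mathcal M(-F)=-\mathcal M(F)$.

For small $c\in\mathbb C^N$, set
$$z_j=\omega_j\lambda_j^ke^{c_j},\qquad\sigma_j=(-1)^{N-j+1},\qquad X_j=\frac{r^{2k}}{z_jz_{j+1}}\quad(j<N),\qquad X_N=0,$$
$$F_c=\sigma_1\log(r^k/z_1)-\sum_{j<N}\sigma_j\log(1+X_j).$$
Since $\omega_j\omega_{j+1}=\omega$ and $\operatorname{Re}\omega\ge0$, we have $|1+X_j|\simeq1+|X_j|$.

Put $r_j=\sqrt{\lambda_j\lambda_{j+1}}$ for $1\le j<N$, with $r_0=0$ and $r_N=\infty$. Let $I_j=[r_{j-1},r_j]$ and $h_j=\operatorname{sech}\log(r^k/|z_j|)$.

Let $\ell=\min(\lambda_1+r,\sqrt t)$. For a weight $w$, let $S(w)$ consist of the smooth radial functions on $\mathbb R^2$ with
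$$|\partial_t^m\partial_x^af|\lesssim_{m,a}w\,t^{-m}\ell^{-|a|}.$$
Write $S_p=S(t^{-p})$. If $f$ depends on the parameter $c$, we require these bounds uniformly, for all $c$-derivatives too. By radial smoothness, $f\in S(w)$ implies $f_r/r\in S(w\ell^{-2})$ for the weights used below.

The formula for $F_c$ shows that $DF_c$, $\partial_cF_c$, $t\partial_tF_c$ and $\tanh\operatorname{Re}F_c$ lie in $S(1)$. It also shows that $\operatorname{sech}\operatorname{Re}F_c\simeq h_j$ on $I_j$. Define
$$L_c\varphi=r^{-2}\big[D^2\varphi-2\tanh(\operatorname{Re}F_c)DF_c\,D\varphi\big]=\frac{D(\mu D\varphi)}{r^2\mu}.$$
Here $D\mu=-2\tanh(\operatorname{Re}F_c)DF_c\,\mu$. On each $I_j$, normalize $\mu$ so that $|\mu|=\operatorname{sech}^2\operatorname{Re}F_c$ and $\mu(\lambda_j)>0$. Its argument lies in $S(1)$, because $D\operatorname{Im}F_c$ and its symbol derivatives are uniformly integrable against $dr/r$. Set
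$$\Lambda_j^c(f)=\int_{I_j}f\mu\,r\,dr\Big/\int_{I_j}\mu\,r\,dr.$$

**Lemma 10.** *There is $\delta_0\in(0,1/2]$ such that the following hold for small constant $c$.*

*(a) $\mathcal M(F_c)\in S_1$, and $\mathcal M(F_c)\in S_{1+\delta_0}$ on $r\ge1$. Moreover,*
$$H_c:=r^{-2}\operatorname{sech}^2(\operatorname{Re}F_c)\big((DF_c)^2-k^2\big)\in S\big(t^{-1}(1+r)^{-2}\big).$$

*(b) $\operatorname{sech}^2\operatorname{Re}F_c\le\sum h_j^2+Cr^2/t$, and $h_ih_j\lesssim r^2/t$ for $i\ne j$.*

*(c) $|\int_{I_j}\mu\,r\,dr|\simeq\lambda_j^2$, and*
$$\Lambda_j^c(\partial_{c_i}F_c)=-\sigma_j\delta_{ij}+S_{\delta_0},\qquad\Lambda_j^c(\mathcal M(F_c))=-\sigma_j\Theta_j(c)/t+S_{1+\delta_0}.$$
*Here $\Theta_N=0$, and for $j<N$,*
$$\Theta_j(c)=kb_j\big(e^{(2-2/k)\operatorname{Re}c_j-c_j-c_{j+1}}-1\big).$$

*Proof.* On $\lambda_j\le r\le\lambda_{j+1}$ we have, modulo $2\pi i$,
$$-\sigma_jF_c=\log Y+E,\qquad Y=Y_1+Y_2,\quad Y_1=z_jr^{-k},\quad Y_2=r^k/z_{j+1}.$$
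The term $E$ is a signed sum of $\log(1+1/X_i)$ for $i<j$ and of $\log(1+X_i)$ for $i>j$. By (5.1), both $E$ and $Y_1Y_2$ lie in $S(r^2/t)$. Also
$$D^2\log Y=k^2-(D\log Y)^2=4k^2Y_1Y_2/Y^2.$$
At $F=\log Y$, the bracket in $\mathcal M$ therefore equals $8k^2Y_1Y_2\bar Y/(Y(1+|Y|^2))$. This proves (a) in this region.

The smooth function $n(Y)=4|Y|^2/(1+|Y|^2)^2$ satisfies
$$n(Y_1+Y_2)=n(Y_1)+n(Y_2)+O(|Y_1Y_2|).$$
This gives the first part of (b) in the same region.

In the two remaining regions, $Y$ has a single term. On $r\le\lambda_1$ we have $E\in(r/\lambda_1)^{2k}S(\lambda_1^2/t)$. On $r\ge1$, $E$ and its $D$-derivatives lie in $S(\lambda_{N-1}^2t^{-1}r^{-2k})$. The claims follow there as well.

For $i<j$, (5.1) gives
$$h_ih_j\lesssim(\lambda_i/\lambda_j)^k\min\big(1,(r/\lambda_i)^{2k}\big)\lesssim r^2/t.$$

For (c), fix a small $\delta_1>0$, and let $J_j=[t^{-\delta_1}\lambda_j,t^{\delta_1}\lambda_j]$. The complement of $J_j$ in $I_j$ has $|\mu|\,r\,dr$-measure $O(t^{-\delta_1}\lambda_j^2)$. By (a), it contributes only to the error terms.

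On $J_j$ we have
$$\sigma_jF_c=\log(r^k/z_j)-X_j+e_j,$$
where, by (5.1) and with $\lambda_0=0$,
$$X_j\in S(t^{-1+C\delta_1}\lambda_j^2),\qquad e_j\in S\big(t^{-1+C\delta_1}(\lambda_{j-1}^2+\lambda_j^2/t)\big).$$
Choose $\delta_1$, and then $\delta_0$, small enough. On $J_j$ we then have $\mu=h_j^2(1+S_{\delta_0})$ and $\partial_{c_i}F_c=-\sigma_j\delta_{ij}+S_{\delta_0}$. Moreover,
$$\sigma_j\mathcal M(F_c)=\frac{kb_j}t-\omega\frac{D(h_j^2DX_j)}{r^2h_j^2}+S_{1+\delta_0}.$$
Now use (5.1) and the identities
$$\int_0^\infty h_j^2\,r\,dr=\frac8\kappa|z_j|^{2/k},\qquad\big[h_j^2DX_j\big]_0^\infty=\frac{8k|z_j|^2}{z_jz_{j+1}}\quad(j<N).$$
Truncating to $J_j$ changes these quantities by a relative error in $S_{\delta_1}$. This proves (c). ∎

Put $\delta=\delta_0/3$. From now on $c=c(t)\in S_\delta$.

**Lemma 11.** *Let $p\ge0$, $\delta'>0$ and $f\in S_{1+p}$, with $\Lambda_j^c(f)\in S_{1+p+\delta'}$ for all $j$. There is $\psi$, lying in $S(t^{-1-p}\ell^2)$ on $r\le\sqrt t$, such that*
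$$\omega L_c\psi+f\in S_{1+p+\delta'},\qquad\psi_r(t,r_j)=0\quad(j<N).$$
*If $f=0$ for $r\ge2$, then $\psi_r=0$ there.*

*Proof.* Fix a nonzero bump function $Z\ge0$ supported in $(1/2,1)$. By the proof of Lemma 10, $\Lambda_j^c(Z(r/\lambda_j))$ is bounded away from zero. Subtract from $f$ multiples of the functions $Z(r/\lambda_j)$, with coefficients in $S_{1+p+\delta'}$, to get $f^\circ$ with all $\Lambda_j^c(f^\circ)=0$.

Solve $\omega L_c\psi=-f^\circ$ from the origin, with $\psi(t,0)=0$. Inductively in $j$, on $I_j$ we have
$$\omega r\mu\psi_r=-\int_{r_{j-1}}^r\mu f^\circ r'\,dr'=\int_r^{r_j}\mu f^\circ r'\,dr'.$$
Use the first integral for $r\le\lambda_j$ and the second for $r\ge\lambda_j$. Since $|\mu|\simeq h_j^2$, we get $|\psi_r|\lesssim rt^{-1-p}$, with the corresponding derivative bounds.

Near the origin, $\mu$ is $r^{2k}$ times a smooth nonvanishing radial function. The substitution $r'=\sigma r$ gives smoothness and the bounds there. ∎

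### 5.2. The iteration

Call $(c,\varphi)$ *good* if
$$c\in S_\delta,\qquad\varphi\in S(\ell^2/t)\cap S_\delta,\qquad\varphi_r(t,r_j)=0\quad(j<N).$$
The addition formula for $\tanh$ gives
$$\mathcal M(F_c+\varphi)=\mathcal M(F_c)+c'\cdot\partial_cF_c+\varphi_t+\omega L_c\varphi+\mathcal K_c(\varphi).\tag{5.2}$$
Here $c$ is frozen in the first term on the right, and
$$\mathcal K_c(\varphi)=A_1H_c\operatorname{Re}\varphi+A_2(\operatorname{Re}\varphi)\varphi_r/r+A_3\varphi_r^2.$$
The $A_i$ are smooth functions of $\varphi$, $\tanh\operatorname{Re}F_c$ and $DF_c$. For good pairs, Lemma 10(a) gives two estimates:

- **(K1)** $\mathcal K_c(\varphi)\in S_{1+\delta}$, including its derivatives in the parameter $c$.
- **(K2)** If $q\ge\delta$, changing $\varphi$ by an element of $S(t^{-1-q}\ell^2)$ changes $\mathcal K_c(\varphi)$ by an element of $S_{1+q+\delta}$.

To start, take $c=0$. Since $\Theta(0)=0$, Lemma 11 applies to $\chi(r)\mathcal M(F_0)$, with $p=0$ and $\delta'=\delta_0$. It gives $\varphi\in S(\min(\ell,1)^2/t)$, and then $\varphi_t$ and $\mathcal K_0(\varphi)$ lie in $S_2$. So we have a good pair with residual in $S_{1+3\delta}$.

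Put $\eta=\delta/(4k+6)$. Suppose a good pair has residual $f=\mathcal M(F_c+\varphi)\in S_{1+p}$. Assume that $p\ge2\delta$, and that $p$ is not the real part of an eigenvalue of the real-linear map $\Theta'(0)$. We improve the residual to $S_{1+p+\eta}$ in three steps.

**Step 1: the parameters.** Solve
$$td'+\Theta'(0)d=\big(t\sigma_j\Lambda_j^c(f)\big)_{j}\in S_p.$$
On the generalized eigenspaces with real part less than $p$, integrate from infinity. On the others, integrate from a fixed time. This gives $d\in S_p$. Replace $c$ by $c+d$. By (5.2), the residual stays in $S_{1+p}$.

We compute the change in its moments. For every value of $c$, we have $\Lambda_j^c(L_c\varphi)=0$, because $\mu D\varphi$ vanishes at both ends of $I_j$. Next, $\Lambda_j^c(\varphi_t)\in S_2$, including $c$-derivatives. This uses $\int h_N^2r^3\,dr<\infty$, which holds since $k\ge3$.

By Lemma 10(c) and (K1), the $j$th moment therefore changes by
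$$-\sigma_j\big(d'+t^{-1}\Theta'(0)d\big)_j+S_{1+p+\delta}.$$
The new moments thus lie in $S_{1+p+\delta}$.

**Step 2: the inner correction.** Apply Lemma 11 to the new residual. Add $\chi(r/\varrho)\psi$ to $\varphi$, where $\varrho=t^{(1-\eta)/2}$. The time derivative of this correction lies in $S_{1+p+\eta}$. By (5.2) and (K2), the residual becomes
$$f_{\rm out}+S_{1+p+\eta},\qquad f_{\rm out}\in S_{1+p},\qquad\operatorname{supp}f_{\rm out}\subset\{r\ge\varrho\}.$$

**Step 3: the outer correction.** Set $q=p-\delta/2$, and
$$\Phi=e^{ik\theta}r^{-k}f_{\rm out},\qquad\Psi(t)=\int_t^\infty e^{\omega(\tau-t)\Delta}\Phi(\tau)\,d\tau.$$
On the support of $\Phi$ we have $t/\ell^2\le t^\eta$. Since $(2k+3)\eta=\delta/2$, it follows that
$$|(1-t\Delta)^{k+3}\partial_t^m\Phi|\lesssim t^{-1-q-m}(r+\sqrt t)^{-k}.$$

For $0\le t\le\tau$, the kernel of $e^{\omega(\tau-t)\Delta}(1-\tau\Delta)^{-k-3}$ is
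$$O\big(\tau^{-1}(1+r/\sqrt\tau)^{-k-3}\big).$$
Indeed, after rescaling to $\tau=1$, the derivatives of its multiplier up to order $k+3$ are uniformly integrable. Convolution with this kernel preserves bounds by $(r+\sqrt\tau)^{-k}$. Time derivatives commute with the integral defining $\Psi$, so
$$|\partial_t^m\Psi|\lesssim t^{-q-m}(r+\sqrt t)^{-k}.$$

We have $\omega\Delta\Psi=-\Psi_t-\Phi$. On $r\ge1$, interior elliptic estimates on balls of radius comparable to $\ell$ show that each space derivative costs a factor $1/\ell$. Write $\Psi=e^{ik\theta}r^{-k}\tilde\psi$. Then, on $r\ge1$,
$$\tilde\psi\in S\big(t^{-q}(\ell/\sqrt t)^k\big),\qquad\tilde\psi_t+\omega r^{-2}(D^2-2kD)\tilde\psi=-f_{\rm out}.$$

Add $(1-\chi(r))\tilde\psi\in S(t^{-1-q}\ell^2)$ to $\varphi$. On $r\ge1$,
$$L_c=r^{-2}(D^2-2kD)+S(r^{-2k})\,r^{-1}\partial_r.$$
This difference of operators, and the cutoff, contribute errors in $S_{q+k/2}$. By (K2), the nonlinear error lies in $S_{1+p+\delta/2}$. Both classes are contained in $S_{1+p+\eta}$. All three steps preserve goodness, which completes the improvement.

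Iterate, increasing $p$ each time by an amount in $[\eta/2,\eta]$ and avoiding the finitely many excluded values. Let $U_n$ be the resulting maps, with profiles $e^{F_c+\varphi}$.

These maps are smooth at the origin, since $W^{\sigma_1}$ is $r^k$ times a smooth radial function. At infinity, $W$ and its derivatives are $O(r^{-k})$, hence square integrable. Each derivative costs at most a fixed power of $t$. So the norm hypotheses of Proposition 5 hold.

### 5.3. Proof of Theorem 1(b)

For a good pair, with $F=F_c+\varphi$, we have
$$|U_t|\le|F_t|\lesssim1/t,\qquad\mathfrak h(U)\lesssim|H_c|+|\varphi_r|/r+|\varphi_r|^2\lesssim1/t.$$
Also $|\varphi|\operatorname{sech}^2\operatorname{Re}F_c\lesssim r^2/t$. Lemmas 10(b) and 2 then give $\nu(U)\lesssim1/t$. Hence Proposition 5 provides a solution $u$ with $\|u-U_n\|_{\mathcal H}\to0$ for a fixed large $n$.

On $I_j$ we have
$$|U_n-B_j|\lesssim h_j,\qquad|\nabla U_n|+|\nabla B_j|\lesssim h_j(r^{-1}+t^{-1/2}).$$
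After rescaling by $\lambda_j$, the difference $U_n-B_j$ tends to zero in $C^1_{\rm loc}(\mathbb R^2\setminus0)$. Dominated convergence gives $\|U_n-B_j\|_{\mathcal H(I_j)}\to0$. Finally,
$$\mathcal T_\lambda-B_j=\sum_{i<j}(B_i-B_i(\infty))+\sum_{i>j}(B_i-B_i(0))$$
tends to zero in $\mathcal H(I_j)$, by separation of scales. Summing over $j$ gives $\|u-\mathcal T_\lambda\|_{\mathcal H}\to0$. ∎
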